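\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\xx}{\langle x\rangle}
\newcommand{\vvo}{\langle v_0\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\hi}{h^{\rm in}}
\newcommand{\ho}{h^{\rm out}}
\newcommand{\bF}{\mathsf F}
\newcommand{\bS}{\mathsf S}
\newcommand{\bL}{\mathsf L}
\newcommand{\bM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title[Uniqueness and nonuniqueness for the Landau equation]{Uniqueness for the Landau equation with bounded data and its failure in the presence of vacuum}
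\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded, polynomially decaying solution of the spatially inhomogeneous Landau equation with soft potentials is unique among weak solutions as long as its mass density is bounded below. No continuity is required of the datum or of either solution. We then show that the lower bound cannot be dropped: a small, compactly supported datum that is H\"older continuous of every order below one can launch two solutions, both classical for positive times. Both results include the Coulomb case.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the Landau equation
\begin{equation}\label{e.Landau}
\cT f:=(\partial_t+v\cdot\nabla_x)f=\bar a^f:D_v^2f+\bar c^ff=\nabla_v\cdot(\bar a^f\nabla_vf-\bar b^ff)
\quad\text{in }(0,T)\times\R^3\times\R^3.
\end{equation}
The coefficients are
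\[
\bar a^h=a*_vh,\qquad a(u)=a_\gamma|u|^{\gamma+2}\Big({\rm Id}-\frac{u\otimes u}{|u|^2}\Big),\qquad
\bar b^h=\nabla_v\cdot\bar a^h,\qquad \bar c^h=-\nabla_v\cdot\bar b^h,
\]
where $a_\gamma>0$ and $\gamma\in[-3,0)$. The Coulomb case is $\gamma=-3$. We set $\|h\|_{L^{\infty,k}}=\|\vv^kh\|_{L^\infty}$.

Henderson, Snelson, and Tarfulea \cite{HST} constructed solutions from data that are merely in $L^{\infty,k}$ and that may contain vacuum. They left the uniqueness of these solutions open, and proved it under two further assumptions. One is H\"older continuity of the datum. The other excludes vacuum: for some $\delta,r,R>0$,
\begin{equation}\label{e.nondeg}
\text{for each $x\in\R^3$ there is $v_x\in B_R$ such that }\fin\ge\delta\text{ on }B_r(x,v_x).
\end{equation}
Henderson and Wang \cite[Theorem 1.2]{HW} relaxed the continuity in $v$ to a logarithmic modulus, and conjectured that the H\"older continuity in $x$ is unnecessary. The Schauder estimate they proposed for this purpose is false \cite{DW}. Nevertheless, Wang \cite{Wang} recently proved the uniqueness conjecture, for all uniformly continuous data in $L^{\infty,44}$ that satisfy \eqref{e.nondeg}.

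Here we settle the role of both assumptions. Continuity can be removed entirely. The exclusion of vacuum cannot be removed, even for H\"older data.

\subsection{Uniqueness away from vacuum}

By a \emph{weak solution} we mean a nonnegative $f\in L^{\infty,\ell}((0,T)\times\R^6)$, for some $\ell>5+\gamma$, such that $\nabla_vf\in L^2_{\rm loc}((0,T)\times\R^6)$, the divergence form of \eqref{e.Landau} holds in distributions, and $f(t)\to\fin$ in $L^1_{\rm loc}$ as $t\searrow0$. Our first result is proved in Section~\ref{s.unique}.

\begin{Theorem}\label{t.unique}
Let $f$ and $g$ be weak solutions on $(0,T)$ with the same datum $\fin\in L^{\infty,16}(\R^6)$. If
\begin{equation}\label{e.mass}
\int_{\R^3}f(t,x,v)\,dv\ge m_0>0\qquad\text{for a.e. }(t,x)\in(0,T)\times\R^3,
\end{equation}
then $f=g$.
\end{Theorem}

No lower bound is imposed on $g$. In terms of the datum alone, we obtain the following.

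\begin{Corollary}\label{c.unique}
If $0\le\fin\in L^{\infty,16}$ satisfies \eqref{e.nondeg}, then the solution of \cite[Theorem 1.2]{HST} is the only weak solution with this datum, on its whole interval of existence.
\end{Corollary}

\subsubsection{Strategy of the proof}
For bounded data one only has $|\nabla_vf|^2\lesssim1/t$, so the energy estimate for $w=g-f$ misses Gronwall's lemma by a logarithm. However, the critical term involves $w$ only through its velocity average $\bar a^w$. An averaging lemma shows that, in $L^2$ in time, this average is smaller than the energy of $w$ by a power of $t$. The lemma uses no regularity of the coefficients.

\subsection{Nonuniqueness with vacuum}

Our second result is proved in Section~\ref{s.non}.

\begin{Theorem}\label{t.non}
Let $\gamma\in[-3,0)$. There are $T>0$ and a nonnegative, compactly supported $\fin\in\bigcap_{\alpha<1}C^\alpha(\R^6)$, smooth on $\{x\ne0\}$, for which \eqref{e.Landau} has two nonnegative solutions $f^0,f^1\in L^{\infty,16}$. Both are uniformly continuous on $[0,T]\times\R^6$ and classical for $t>0$, and they differ at arbitrarily small times. For any given $\alpha<1$, the norm $\|\fin\|_{C^\alpha}$ may be taken arbitrarily small.

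If compact support in $x$ is given up, and only continuity of the solutions is asked for, one may also arrange that $\fin\ge ce^{-1/|x|}$ for all $x\neq0$ and $|v|\le1$, with $c>0$.
\end{Theorem}

Thus vacuum at a single point at the initial time is enough to destroy uniqueness.

\subsubsection{Strategy of the proof}
The datum is an infinite chain of thin beams that accumulate at $x=0$. Each beam passes just above the sharp upper edge of its predecessor. If the predecessor keeps its edge, the beam crosses empty space and keeps its own edge. If the predecessor has been blurred, the beam meets particles, its velocities receive a random \emph{kick}, and it is blurred in turn. Since the chain has no first member, both scenarios are consistent.

The difficulty is that the kicks must grow along the chain, while no beam may blur itself. We use a cycle of three beams. A beam $\bF$ focuses in two directions, which concentrates its effect. A short-lived beam $\bS$ streams through this focus and produces a thicker edge. A layered beam $\bL$ then kicks the next, larger, copy of $\bF$. An auxiliary beam $\bM$ mixes the layers of $\bF$, which makes pointwise lower bounds possible.

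\subsection{Related work}

Corollary~\ref{c.unique} extends \cite[Theorem 1.2]{HW} and the weak-strong uniqueness result of \cite{Wang} to discontinuous data. The duality argument of \cite{Wang} takes its small parameter from uniform continuity. It also covers uniformly continuous distributional solutions with no velocity gradient, which we do not treat. Negative Sobolev norms were used by Alonso, Gualdani, and Sun \cite{AGS} to prove uniqueness for a viscous Landau equation. Our averaging lemma is an elementary variant of those in \cite{GLPS,DL}.

Uniqueness is known to hold with vacuum for data in a weighted $H^4$ space \cite{HSTmass}, and for bounded solutions of the homogeneous Coulomb equation \cite{Fournier}. We take the stochastic representation of solutions from \cite{HSTmass}. Nonuniqueness has recently been announced for the hard-sphere Boltzmann equation \cite{OpenAI} and for the Vlasov-Poisson system \cite{VP}. The latter work also uses beams, and finite approximations that remain apart as their data merge. We know of no earlier nonuniqueness result for bounded solutions of \eqref{e.Landau}.

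\subsection{Two questions}
We do not know whether Lipschitz data with vacuum have unique solutions. Nor do we know whether \eqref{e.mass} may be assumed at $t=0$ only, since transport can create vacuum.

\subsection{Notation}
We write $\vv=(1+|v|^2)^{1/2}$ and $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. The relation $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. In Section~\ref{s.unique}, constants depend on $\gamma$, $T$, $m_0$, and the weighted norms of $f$, $g$, and $\fin$. The notations of Sections \ref{s.unique} and \ref{s.non} are independent.

\section{Uniqueness away from vacuum: Theorem \ref{t.unique}}\label{s.unique}

We first record some standard bounds; compare \cite{CSS,HST}. If $h\in L^{\infty,\ell}$ with $\ell>5+\gamma$, then
\begin{equation}\label{e.coef}
|\bar a^h|\lesssim\vv^2,\qquad|\bar b^h|\lesssim\vv,\qquad|\bar c^h|\lesssim1.
\end{equation}
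For a unit vector $e$ we have $e\cdot\bar a^he=a_\gamma\int|v-v_*|^\gamma|(v-v_*)\times e|^2h(v_*)\,dv_*$. Hence
\begin{equation}\label{e.aniso}
|e\cdot\bar a^he|\lesssim\|h\|_{L^{\infty,11}}\vv^\gamma(1+|v\times e|^2),\qquad|\bar b^h|\lesssim\|h\|_{L^{\infty,11}}\vv^{\gamma+1}.
\end{equation}
If also $h\ge0$ and $\int h\,dv\ge m_0/2$, then a fixed amount of mass lies in a fixed ball and outside a thin cylinder around $v+\R e$. Therefore
\begin{equation}\label{e.ell}
e\cdot\bar a^he\gtrsim\vv^\gamma(1+|v\times e|^2).
\end{equation}

The proof rests on three estimates, which we establish in Section~\ref{s.tech}.

\begin{Lemma}\label{l.energy}
Let $g$ be a weak solution. Let $h$ be bounded, with $\nabla_vh\in L^2_{\rm loc}$ and $\cT h=\nabla_v\cdot(\bar a^g\nabla_vh-\bar b^gh)+\mathcal S$, where $\mathcal S\in L^\infty_{\rm loc}$. Let $\Phi>0$ be smooth, with $|v\cdot\nabla_x\Phi|+\vv|\nabla_v\Phi|\lesssim\Phi$. For $u=h$ or $u=h_+$, and $0<s<t$,
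\[
\int\Phi u^2(t)+\int_s^t\!\!\int\Phi\,\nabla_vu\cdot\bar a^g\nabla_vu\le\int\Phi u^2(s)+\int_s^t\!\!\int(C\Phi u^2+2\Phi u\mathcal S),
\]
provided that the integrals on the right converge absolutely.
\end{Lemma}

\begin{Proposition}\label{p.reg}
If a weak solution $f\in L^{\infty,16}$ satisfies \eqref{e.mass}, then, for $t\le1$,
\[
|\nabla_vf|\lesssim t^{-1/2}\vv^{-27/2}\qquad\text{and}\qquad|D_v^2f|\lesssim t^{-1}\vv^{-11}.
\]
\end{Proposition}

\begin{Lemma}\label{l.avg}
Let $\tau\le1$, let $W,G,H\in L^2((0,\tau)\times\R^6)$, and suppose that $\cT W=\nabla_v\cdot G+H$ and $W(0)=0$. Then
\[
\int_0^\tau\|W(t)\|_{L^2_xH^{-1}_v}^2\,dt\lesssim\tau^{1/3}\|W\|_{L^2}^2+\tau^{4/3}\big(\|G\|_{L^2}^2+\|H\|_{L^2}^2\big).
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{t.unique}]
\step{Step 1: decay.} By \eqref{e.coef}, the function $\phi=\|\fin\|_{L^{\infty,16}}e^{Ct}\vv^{-16}$ is a supersolution of the linear equation with the coefficients of $g$. Apply Lemma~\ref{l.energy} to $(g-\phi)_+$ with the weight $(1+|x|^2+|v|^2)^{-4}$. Gronwall's lemma gives $g\le\phi$. The same argument applies to $f$, so both solutions lie in $L^{\infty,16}$.

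\step{Step 2: a weak norm of the difference.} Let $w=g-f$, and set
\[
\Phi=\vv^{16}(\vv^2+|x|^2)^{-2},\qquad\Psi=\vv^4\xx^{-2},\qquad W=\Psi w.
\]
The weight $\Phi$ is admissible in Lemma~\ref{l.energy}, and $\vv^4\Psi^2\le\Phi\le\vv^{16}\xx^{-4}$. We have
\[
\cT w=\nabla_v\cdot\mathcal F,\qquad\mathcal F=\bar a^g\nabla_vw-\bar b^gw+\mathcal R,\qquad\mathcal R=\bar a^w\nabla_vf-\bar b^wf.
\]
Thus $\cT W=\nabla_v\cdot G+H$, with $G=\Psi\mathcal F$ and $|H|\lesssim|G|+\vv|W|$. Define
\[
m(t)=\|W(t)\|^2_{L^2_xH^{-1}_v}\qquad\text{and}\qquad\mathcal J(\tau)=\int_0^\tau\frac{m(t)}t\,dt.
\]
The flux $\mathcal F$ is the difference of the fluxes of $g$ and $f$. Applying Lemma~\ref{l.energy} to each solution separately shows that $G\in L^2$ up to $t=0$. Lemma~\ref{l.avg} then gives $\int_0^\tau m\lesssim\tau^{4/3}$. In particular, $\mathcal J(\tau)<\infty$.

Since $|a(u)|+|\nabla a(u)|\lesssim|u|^{-2}\mathbf 1_{|u|\le1}+\langle u\rangle^2$, the map $\varphi\mapsto\vv^{-4}a*(\vv^{-4}\varphi)$ is bounded from $L^2_v$ to $H^1_v$. By duality,
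\begin{equation}\label{e.dual}
\|\vv^{-4}\bar a^w\|_{L^2_v}+\Big|\int w\,dv\Big|\lesssim\|\vv^4w\|_{H^{-1}_v}.
\end{equation}
Similarly, $\|\vv^{-4}\bar b^w\|_{L^2_v}\lesssim\|\vv^4w\|_{L^2_v}$. Together with Proposition~\ref{p.reg}, these bounds yield
\begin{equation}\label{e.R}
\int\Phi\vv^3|\mathcal R|^2\,dx\,dv\lesssim\frac{m(t)}t+\int\Phi w^2\,dx\,dv.
\end{equation}

\step{Step 3: the energy of $w$.} We apply Lemma~\ref{l.energy} with $\mathcal S=\nabla_v\cdot\mathcal R=\bar a^w:D_v^2f+\bar c^wf$. Fix $(t,x)$. If $\int g\,dv\ge m_0/2$, then $\bar a^g\gtrsim\vv^{-3}{\rm Id}$ by \eqref{e.ell}, and an integration by parts gives
\[
\int\Phi w\mathcal S\,dv\le\frac14\int\Phi\,\nabla_vw\cdot\bar a^g\nabla_vw\,dv+C\int\Phi\big(w^2+\vv^3|\mathcal R|^2\big)\,dv.
\]
Otherwise, $|\int w\,dv|\ge m_0/2$. The Hessian bound of Proposition~\ref{p.reg} and \eqref{e.dual} then give
\[
\int\Phi|w\mathcal S|\,dv\lesssim t^{-1}\xx^{-4}\lesssim t^{-1}\|W(t,x,\cdot)\|^2_{H^{-1}_v}.
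\]
Integrating in $x$, and using \eqref{e.R} and Gronwall's lemma, we find, for $\tau\le1$,
\begin{equation}\label{e.E}
\sup_{t\le\tau}\int\Phi w^2+\int_0^\tau\!\!\int\Phi\,\nabla_vw\cdot\bar a^g\nabla_vw\lesssim\mathcal J(\tau).
\end{equation}

\step{Step 4: conclusion.} By \eqref{e.coef}, \eqref{e.R}, and \eqref{e.E}, on $(0,\tau)$ we have $\|G\|_{L^2}^2+\|H\|_{L^2}^2\lesssim\mathcal J(\tau)$ and $\|W\|_{L^2}^2\lesssim\tau\mathcal J(\tau)$. Lemma~\ref{l.avg} now gives $\int_0^\tau m\lesssim\tau^{4/3}\mathcal J(\tau)$. Hence
\[
\mathcal J(\tau)\le\sum_{i\ge0}\frac{2^{i+1}}\tau\int_0^{2^{-i}\tau}m\,dt\lesssim\tau^{1/3}\mathcal J(\tau).
\]
It follows that $w=0$ on an interval whose length depends only on the uniform bounds. Repeating the argument covers $(0,T)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.unique}]
Under \eqref{e.nondeg}, the solution $f$ of \cite{HST} satisfies $\bar a^f\gtrsim\vv^\gamma{\rm Id}$ uniformly on $(0,T)\times\R^6$ \cite[Lemma 2.5]{HST}. Given its decay, this implies \eqref{e.mass}. By Lemma~\ref{l.energy}, it also implies that $\nabla_vf$ is locally square integrable up to $t=0$. As recalled below, $f$ is then continuous in $L^2_{\rm loc}$ up to $t=0$, so it attains its datum strongly. Theorem~\ref{t.unique} applies.
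\end{proof}

\subsection{Proofs of the three estimates}\label{s.tech}

\begin{proof}[Proof of Lemma \ref{l.energy}]
Functions with $h\in L^2_{t,x}H^1_v$ and $\cT h\in L^2_{t,x}H^{-1}_v$ locally are continuous in time with values in $L^2_{\rm loc}$, and they obey the chain rule. This is seen by mollifying in $x$ and, on a much smaller scale, in $v$. Test the equation with $u\Phi\chi^2$, where $\chi$ is a cutoff at a large scale in $(x,v)$. Write $2u\,\bar b^g\cdot\nabla_vu=\bar b^g\cdot\nabla_v(u^2)$ and integrate this term by parts. By \eqref{e.coef} and Young's inequality, all error terms are bounded by $C\Phi u^2$ plus half of the dissipation. Finally, let $\chi\nearrow1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.reg}]
We use the change of variables of \cite{CSS}. Fix $z_0=(t_0,x_0,v_0)$. Let $S$ be the positive symmetric matrix with $|Se|^2=\vvo^\gamma(1+|v_0\times e|^2)$ for unit $e$, and let $r=\sqrt{t_0}/(2\vvo)$. Then $r|S|\le\sqrt{t_0}/2$. Define
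\[
f_{z_0}(t,x,v)=f(t_0+r^2t,\ x_0+r^2tv_0+r^3Sx,\ v_0+rSv).
\]
On $Q_1$, this function is $O(\vvo^{-16})$, and it solves \eqref{e.Landau} with the coefficients $\bar A=S^{-1}\bar a^fS^{-1}$, $rS^{-1}\bar b^f$, and $\bar C=r^2\bar c^f$. By \eqref{e.aniso} and \eqref{e.ell}, these are bounded and $\bar A\approx{\rm Id}$, uniformly in $z_0$.

The De Giorgi estimate of \cite{GIMV} bounds a H\"older norm on $Q_{1/2}$ of a weak solution of such an equation by its supremum on $Q_1$. Undoing the scaling, we obtain $\beta\in(0,1)$ such that, for $|v-v'|\le1$,
\[
|f(t,x,v)-f(t,x',v')|\lesssim\vv^{-11}\big(t^{-3/2}|x-x'|+t^{-1/2}|v-v'|\big)^\beta.
\]
Increments of $\bar a^f$ and $\bar c^f$ are the coefficients associated with increments of $f$. By \eqref{e.coef} and \eqref{e.aniso}, $\bar A$ and $\bar C$ are therefore H\"older continuous in $(x,v)$ on $Q_1$, uniformly in $z_0$. They are also locally H\"older continuous in time, so $D_v^2f$ is locally H\"older continuous \cite{HS}.

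The Schauder estimate \cite[Theorem 1.1]{HW} bounds the $C^{\beta/3}_xC^\beta_v$ seminorm of $D_v^2f_{z_0}$ on $Q_{1/2}$ by $C\|f_{z_0}\|_{L^\infty(Q_1)}$. Here $C$ depends only on the ellipticity and on the $C^{\beta/3}_xC^\beta_v$ norms of the coefficients. By interpolation, $|\nabla_vf_{z_0}(0)|+|D_v^2f_{z_0}(0)|\lesssim\vvo^{-16}$. The claim follows because $|(rS)^{-1}|\lesssim t_0^{-1/2}\vvo^{5/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.avg}]
Take the Fourier transform in $(x,v)$. Fix $\xi\ne0$ and $\eta_0$, and set $\eta(t)=\eta_0-t\xi$ and $u(t)=\hat W(t,\xi,\eta(t))$, with $u=0$ for $t<0$. Then $|u'|\le\langle\eta(t)\rangle q$, where $q^2=|\hat G|^2+|\hat H|^2$ is evaluated along the same line. Let $K=\tau^{-1/3}$.

Suppose that $|\eta(t)|\le K$ for some $t\in[0,\tau]$. Then the interval $I=\{t\le\tau:|\eta(t)|\le2K\}$ has length at least $K/|\xi|$, so
\[
\sup_I|u|^2\lesssim\frac{|\xi|}K\int_0^\tau|u|^2+K^2\tau\int_0^\tau q^2.
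\]
Since $\int_0^\tau\langle\eta(t)\rangle^{-2}dt\le\min\{\tau,\pi/|\xi|\}$, we deduce that
\[
\int_0^\tau\frac{|u|^2}{\langle\eta(t)\rangle^2}\,dt\lesssim\frac1K\int_0^\tau|u|^2+K^2\tau^2\int_0^\tau q^2.
\]
This bound is trivial if $|\eta(t)|>K$ on $[0,\tau]$. Integrating in $(\xi,\eta_0)$ finishes the proof.
\end{proof}

\section{Nonuniqueness with vacuum: Theorem \ref{t.non}}\label{s.non}

We use the following case of \cite[Theorem 1.2 and Proposition 3.1]{HST}. Let $0\le\fin\le1$ be smooth, supported in $\{|v|\le3\}$, and bounded below on some ball. Then there is a solution $0\le f\le C\vv^{-16}$ on $[0,T]$ that is smooth for $t>0$ and continuous up to $t=0$. The constants $C$ and $T$ depend only on $\gamma$. The interior estimates used there to construct $f$ (the lower bound of \cite[Lemma 2.5]{HST}, followed by the De Giorgi and Schauder estimates) depend in addition only on the ball and the lower bound on it. Hence a sequence of such solutions with a common initial lower bound has a subsequence that converges locally uniformly, for $t>0$, to a classical solution.

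\subsection{Backward paths}

For such a solution, consider the diffusion
\[
dX_\rho=-V_\rho\,d\rho,\qquad dV_\rho=\sqrt{2\bar a^f(t-\rho,X_\rho,V_\rho)}\,d\beta_\rho,\qquad(X_0,V_0)=(x,v),
\]
where $\beta$ is a Brownian motion. We regard it as a path that \emph{starts} at time $t$ and \emph{ends} at time $0$. It\^o's formula gives
\begin{equation}\label{e.FK}
f(t,x,v)=\mathbb E\big[e^{\int_0^t\bar c^f}\fin(X_t,V_t)\big],\qquad1\le e^{\int_0^t\bar c^f}\le e^{Ct}.
\end{equation}
If $\fin=\sum_B\fin^B$, the same expectation defines a decomposition $f=\sum_Bf^B$.

We identify a point $(t,x,v)$ with the \emph{line} $t'\mapsto x+(t'-t)v$. For an affine function $\zeta(t,x)$, we write $\zeta(t')$ and $\dot\zeta$ for its value and slope along a line. If $t'$ is fixed, then $\zeta(t')$ is a martingale along the path. Its quadratic variation grows, at time $t''$, at the rate
\begin{equation}\label{e.QV}
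2(t'-t'')^2\,\nabla_x\zeta\cdot\bar a^f\nabla_x\zeta.
\end{equation}

Let $Z$ be a continuous martingale started at $0$, with final value $Z_*$ and total quadratic variation $\langle Z\rangle$. The Dambis-Dubins-Schwarz theorem gives
\begin{align}
\PP(\sup|Z|\ge b,\ \langle Z\rangle\le q)&\le2e^{-b^2/2q},\label{e.tail}\\
\PP(Z_*\in I)&\ge\PP(\beta_q\in I\text{ for all }q\in[q_0,q_1])-\PP(\langle Z\rangle\notin[q_0,q_1]),\label{e.DDS}
\end{align}
where now $\beta$ is one-dimensional. Applying \eqref{e.tail} to $\int\mathbf 1_{|V|\le5}\,dV$, we also get, for $\eps\le1$,
\begin{equation}\label{e.straight}
\PP\big(\min\{|V_0|,|V_t|\}\le3\text{ and }\operatorname{osc}V>\eps\big)\le Ce^{-c\eps^2/t}.
\end{equation}

\subsection{The initial datum}

The beams come in generations $j\ge j_0$, and larger $j$ act earlier. We first fix a large integer $n$, and then a large $j_0$. Set
\[
N=j^n,\qquad\theta_j=2^{-2j-1},\qquad\lambda_j=(j!)^{-n}.
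\]
Implied constants are independent of $j$. We write $A\lessapprox A'$ if $A\le j^CA'$ with $C$ \emph{independent of $n$}. A quantity is \emph{negligible} if it is $O(e^{-cj^3})$. It then remains negligible after division by powers of $\lambda_j$, $\theta_j$, or $1/N$.

\subsubsection{The skeleton}
Let $c_m$ run around the square $\{0,1\}^2$, with $c_{2j}-c_{2j+1}=(-1)^je_2$ and $c_{2j-1}-c_{2j}=(-1)^je_1$. In the horizontal $(x_1,x_2)$ plane, define
\[
\ell_m(t)=c_mt-\sum_{i>m}2^{-i}(c_{i-1}-c_i).
\]
Then $\ell_m$ meets $\ell_{m+1}$ at time $2^{-m-1}$, whereas
\begin{equation}\label{e.skew}
|\ell_m(t)-\ell_i(t)|\ge2^{-m}/12\qquad\text{for all $t$ and all }i\ge m+2.
\end{equation}
Indeed, in the frame $(c_m-c_{m+1},c_{m+1}-c_{m+2})$, the difference is $(\epsilon_1t-a_1,\epsilon_2t-a_2)$, with $\epsilon_1,\epsilon_2\in\{0,1\}$, $2^{m+1}a_1\in[\frac34,1]$, and $2^{m+1}a_2\in[\frac38,\frac12]$.

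Generation $j$ consists of beams $\bF,\bS,\bM$ attached to $\ell_{2j+1}$ and a beam $\bL$ attached to $\ell_{2j}$. We add the subscript $j$ when needed. The chain is
\[
\cdots\to\bL_{j+1}\to\bF_j\to\bS_j\to\bL_j\to\bF_{j-1}\to\cdots,
\]
and $B^-$ and $B^+$ denote the predecessor and successor of $B$.

\subsubsection{Units and parameters}
In generation $j$, we measure time and horizontal lengths in units of $\theta_j$, and heights in units of $\lambda_j\theta_j$. Quantities from neighboring generations are converted to these units. Passing from $j$ to $j-1$ multiplies the first unit by $4$ and the second by $4N$.

Define $(p,y)$ by $(x_1,x_2)-\ell_{2j+1}=\theta_j(p,(-1)^jy)$. Thus $\ell_{2j}$ is the line $p=0$, $y=t-1$. The junction $\bL_{j+1}\to\bF$ occurs at $t=1/2$, and $\bL\to\bF_{j-1}$ occurs at $t=2$. Let
\[
r=N^{-2},\qquad\tau=N^{-6},\qquad\nu=N^{-16},\qquad\delta=N^{-35},\qquad Y=N\delta.
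\]
The remaining parameters are
\[
\begin{array}{c|cccccccccc}
B&T_B&T_B^*&\sigma_B&R_B&\eta_B&U_B&e_B&\kappa_B&d_B\\\hline
\bF&T_\bS-\tau&T_\bF+2\tau&1&j^6&j^{-2}&&&&\\
\bS&1+\nu\tau&T_\bS+\delta&N^2&j^{10}&j^{-3}&\nu&N^5\delta&N^{12}\delta^{-2}&\delta/j\\
\bL&2&3&N^2&j^6&j^{-4}&1-\nu&jY&jN\delta^{-2}&N^2/\kappa_\bL
\end{array}
\]
together with $W_B=j^2R_B^{1/2}\sigma_B$ and $P=jW_\bL$. The beam $B$ acts on its successor near time $T_B$, and we follow it until time $T_B^*$. Its edge has width $\sigma_B$.

Each beam has a lateral coordinate $y_B$ and a height $\zeta_B$. We set $y_\bF=y$ and, for $B=\bS,\bL$,
\[
y_B=y_{B^-}-U_B(t-T_{B^-}),\qquad\zeta_B=\zeta_{B^-}-\kappa_By_B.
\]
In particular, $y_\bL=y-(t-1)$. In the original units, we require that $\zeta_{\bF_{j-1}}=\zeta_{\bL_j}$ and that $\zeta_{\bF_j}\to x_3$ as $j\to\infty$. Each height is then $x_3$ plus a convergent sum of affine functions of $(t,x_2)$, with coefficients $O(N^C\lambda_j)$.

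The beam $\bL$ has layers centered at the heights
\[
z_k(t)=kP\,\frac{T'-t}{T'-2},\qquad|k|\le\frac N{\delta P},
\]
where $T'=4+o(1)$ is the time $T_{\bF_{j-1}}$. The beam $\bF$ has one layer for each layer of $\bL_{j+1}$. We write $z_k^-$, $P^-$, and $\sigma^-=\sigma_{\bF^-}$ for the quantities belonging to $\bL_{j+1}$. In the present units,
\[
\sigma^-\approx N,\qquad P^-\approx j^6N,\qquad H:=\max_k|z_k^-(1/2)|\approx1/\delta.
\]

\subsubsection{The beams}
To a line we attach an incoming and an outgoing height. For $B=\bS,\bL$, let $s$ be the time at which $y_{B^-}=0$. Set
\[
\begin{array}{lll}
\bF,\text{ layer }k:&\hi=(\zeta_\bF-z_k^-)(1/2),&\ho=\zeta_\bF(T_\bF),\\
\bS:&\hi=\zeta_\bF(s),&\ho=\zeta_\bS(T_\bS),\\
\bL,\text{ layer }k:&\hi=\zeta_\bS(s),&\ho=(\zeta_\bL-z_k)(2).
\end{array}
\]
For $q\in[1,4]$, let $E_B(q)$ be the set of lines that satisfy, in some layer, the \emph{vertical conditions}
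\[
|\hi-10\sigma_{B^-}|\le q\sigma_{B^-},\qquad-qW_B\le\ho\le q\sigma_B,
\]
and the \emph{horizontal conditions} $|p(1)|,|\dot p|\le q\eta_B$ and
\[
\begin{array}{ll}
\bF:&|y(1/2)|\le qY,\quad|y(T_\bF)|\le q\delta Y,\\
\bS:&|s-T_\bF|\le qd_\bS,\quad|\dot y_\bS|\le qe_\bS,\\
\bL:&|s-s_k|\le qd_\bL,\quad|\dot y_\bL|\le qe_\bL,\quad\text{where }\kappa_\bL U_\bL(s_k-T_\bS)=z_k(T_\bS).
\end{array}
\]
We need three variants of these sets.
\begin{itemize}
\item $\hat E_B$ is $E_B(4)$ with the condition on $\ho$ relaxed to $|\ho|\le4W_B$.
\item $E_B^*=\hat E_B$, except that for $\bF$ the condition on $\hi$ is relaxed to $|\zeta_\bF(1/2)|\le2H$.
\item $G_B$ is $E_B(1)$ with the condition on $\ho$ replaced by $0\le\ho\le20\sigma_B$. For $\bF$, the condition on $\hi$ is also replaced by $|\zeta_\bF(1/2)|\le H/2$.
\end{itemize}
The mixer crosses the plane $x_3=0$ at time $T_\bM=T_\bF-r$. The set $E_\bM(q)$ consists of the lines with velocity within $qr/j$ of $(c_{2j+1},0)+e_1+e_3$ that satisfy $|p|,|y|\le q/j$ and $|x_3|/\theta_j\le qr/j$ at time $T_\bM$.

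Let $\psi_B$ equal $1$ on $E_B(2)$ and be supported in $E_B(3)$. We take it to be a product of standard cutoffs in the quantities above, summed over the layers. Let $\fin^B=A_B\psi_B$, evaluated at time $0$, where
\[
A_\bM=\frac{\lambda_j^2}{\theta_j}(P^-)^2(j/r)^4,\qquad
A_B=\frac{\lambda_j}{\theta_j}\alpha_B,\qquad\alpha_B=\frac{c_0R_{B^+}\sigma_{B^+}^2}{\mathcal Q_B}\quad(B\ne\bM).
\]
Here $c_0$ is a small constant fixed after Lemma~\ref{l.kick}, and
\begin{equation}\label{e.Q}
\mathcal Q_\bF=\tau^2\cdot K\cdot YH\cdot\frac{\delta Y}\nu,\qquad
\mathcal Q_\bS=1\cdot\eta_\bS\cdot\frac{\nu d_\bS}{\tau^2}\cdot e_\bS\tau,\qquad
\mathcal Q_\bL=1\cdot\eta_\bL\cdot d_\bL\sigma_\bS\cdot\eta_\bL,
\end{equation}
with $K=\int_0^{\eta_\bF}(u^2+\nu^2)^{(\gamma+2)/2}du$. Since $1\lessapprox K\lessapprox1$ and $\sigma_{\bL^+}=4N$, we have
\begin{equation}\label{e.amp}
\alpha_\bF\lessapprox N^{-2}\delta^{-2},\qquad\alpha_\bS\lessapprox N^9\delta^{-2},\qquad\alpha_\bL\lessapprox N^{-1}\delta^{-2}.
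\end{equation}

The datum $\fin$ is the sum of the $\fin^B$ over all generations $j\ge j_0$. For the last assertion of Theorem~\ref{t.non}, we add a background $\chi(v)e^{-1/|x|}$, where $0\le\chi\in C_c^\infty(B_3)$ is small and positive on $\bar B_1$.

In the original variables, $A_B\le N^C\lambda_j/\theta_j$ and $|\nabla\psi_B|\le N^C/(\lambda_j\theta_j)$. Hence
\begin{equation}\label{e.Holder}
\|\fin^B\|_{C^\alpha}\le N^C\lambda_j^{1-\alpha}\theta_j^{-2},
\end{equation}
which is summable for every $\alpha<1$. Generation $j$ is supported in $\{|x|\lesssim\theta_j,\ |v|\le3\}$. Thus $\fin$ has the properties claimed in Theorem~\ref{t.non}.

\subsection{The two solutions}

Let $f^{J,0}$ be the solution whose datum omits all generations $j>J$. Let $f^{J,1}$ be the solution with the same datum, except that the cutoff in $\ho$ for $\bF_J$ is widened: it equals $1$ on $\{|\ho|\le2W_\bF\}$ and is supported in $\{|\ho|\le3W_\bF\}$. The main estimate is the following.

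\begin{Proposition}\label{p.domino}
Let $j_0\le j\le J$. At time $2\theta_j$, on the lines of $G_{\bL_j}$ with $\ho=10\sigma_\bL$, we have
\[
f^{J,0}\le e^{-j^2}\qquad\text{and}\qquad f^{J,1}\gtrsim j^{-3}A_{\bL_j},
\]
uniformly in $J$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{t.non}]
By \eqref{e.Holder}, both sequences of data converge uniformly to $\fin$, and they are uniformly H\"older continuous. They have a common lower bound on a ball. Along a subsequence, $f^{J,i}$ therefore converges to a classical solution $f^i$, for $i=0,1$. By \eqref{e.FK} and \eqref{e.straight}, $f^{J,i}(t,x,v)-f^{J,i}(0,x-tv,v)\to0$ as $t\searrow0$, uniformly in $x$, $v$, and $J$. Hence $f^i$ is continuous up to $t=0$, with datum $\fin$.

In the absence of the background, \eqref{e.FK} and the bound $\mathbb E\sup|V|^2\lesssim\vv^2$ show that $f^i\to0$ as $|x|\to\infty$ for bounded $v$. Together with the decay in $v$, this gives uniform continuity.

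Finally, $A_{\bL_j}\ge e^{-Cj\log j}$. Proposition~\ref{p.domino} thus gives $f^0(2\theta_j)\ne f^1(2\theta_j)$ for all large $j$.
\end{proof}

\subsection{The geometry of the beams}

Fix a generation $j$ and consider times $t\le3$. Call a path \emph{straight} if its velocity oscillates by at most $\eps=2^{-j/2}$. By \eqref{e.straight}, the event that a path starts or ends in $\{|v|\le3\}$ without being straight has negligible probability. Along a straight path, all quantities in the horizontal conditions vary by $O(N^C\eps)$, which is smaller than any power of $1/N$. In particular, $f^B$ is negligible outside the horizontal conditions of $E_B(4)$.

A \emph{path of $B$} is a straight path that satisfies these horizontal conditions throughout. Since $f\lesssim\vv^{-16}$, a negligible part of $f$ makes a negligible contribution to $\bar a^f$ at bounded velocities. We discard such contributions without further comment.

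\begin{Lemma}\label{l.meet}
Along a path of $B\in\{\bF,\bS,\bL\}$, up to time $T_B^*$, the other beams contribute to $\bar a^f$ only during the following encounters, each of which affects both participants.
\begin{enumerate}
\item $\bF$ and $\bS$ meet when $|t-T_\bF|\lesssim\delta/j$. On a path of $\bS$, we then have $|t-s|\lesssim\delta Y/\nu$.
\item $\bS$ and $\bL$ meet when $|t-T_\bS|\lesssim\delta/j$. On a path of $\bL$, we then have $|t-s|\lesssim e_\bS\tau=\delta/N$.
\item $\bL$ and $\bF_{j-1}$ meet when $|t-2|\lesssim j^{-2}$. On a path of $\bF_{j-1}$, this lasts for a time $O(\eta_\bL)$. The same holds for $\bL_{j+1}$ and $\bF$ near $t=1/2$.
\item $\bF$ and $\bL$ meet when $|t-1|\lesssim\delta$.
\item $\bM$ meets $\bF$, $\bS$, and $\bL$ when $|t-T_\bM|\le r/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In the original units, a beam attached to $\ell_m$ stays within $o(2^{-m}+t)$ of that line. For a mixer this holds while it is near $\{x_3=0\}$, which is the only time it can meet the other beams. This gives (5). By \eqref{e.skew}, beams attached to nonconsecutive lines do not meet. Their total contribution is negligible, by \eqref{e.straight} applied to the sum of their data. The background contributes $O(e^{-c/\theta_j})$ plus a negligible amount.

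Beams attached to consecutive lines meet only near the intersection of those lines, which gives (3). Near $t=1/2$, the beam $\bS$ has $|y|\approx\nu$, while $\bL_{j+1}$ has $|y|\lesssim jY$. These two do not meet. The rest follows from $|s_k-T_\bS|\lesssim\delta/j$ and from
\[
\bF:\ |y|\lesssim Y(\delta+|t-T_\bF|);\qquad
\bS:\ |y|\approx\nu|t-s|,\ \ |y_\bS|\lesssim\nu\delta+e_\bS|t-T_\bF|;\qquad
\bL:\ |y_\bS|\approx|t-s|.\qedhere
\]
\end{proof}

For $B=\bS,\bL$, the definitions give
\begin{equation}\label{e.id}
\zeta_B(s)=\hi+\kappa_BU_B(s-T_{B^-}),\qquad\dot\zeta_{B^-}=\dot\zeta_B+\kappa_B\dot y_B.
\end{equation}
Consequently, on $E_\bF^*$, on $E_\bS^*$, and on layer $k$ of $E_\bL^*$, respectively,
\begin{equation}\label{e.slopes}
|\dot\zeta_\bF|\lesssim\frac1\delta,\qquad|\dot\zeta_\bS|\lesssim\frac{N^2}{j\delta},\qquad|\zeta_\bL-z_k|+|\dot\zeta_\bL-\dot z_k|\lesssim W_\bL.
\end{equation}
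The $z_k$ are $\gtrsim jW_\bL$ apart for $t\le3$. Hence at most one layer of $E_\bL^*$ passes through any point $(t,x)$.

The next lemma says that each beam passes just above the edge of its predecessor.

\begin{Lemma}\label{l.shadow}
Let $(t,x)$ be a point of a line in $\hat E_{B^+}$ during its encounter with $B$. Consider any line through $(t,x)$ that satisfies the conditions defining $E_B^*$, except possibly the one on $\ho$. If $B=\bL$, assume that the two lines have the same layer index $k$. Then the second line has $5\sigma_B\le\ho\le15\sigma_B$. When $B=\bL$, no other layer of $E_\bL^*$ passes through $(t,x)$.
\end{Lemma}

\begin{proof}
The first line has $\hi\in[6\sigma_B,14\sigma_B]$. We show that this differs by $o(\sigma_B)$ from the height of $(t,x)$, which in turn differs by $o(\sigma_B)$ from the outgoing height of the second line. Each difference is a slope times a duration, and we use Lemma~\ref{l.meet}, \eqref{e.id}, and \eqref{e.slopes}. The slope of the second line is determined by its incoming height and by the point $(t,x)$, so it too obeys \eqref{e.slopes}.

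For $B=\bF$, the two differences are of order $(N^{17}/\delta)(\delta Y/\nu)=1/N$ and $(1/\delta)(\delta/j)$. For $B=\bS$, they are of order $(j^2N^2/\delta)(\delta/N)=j^2N$ and $(N^2/(j\delta))(\delta/j)$. For $B=\bL$, we measure heights from $z_k$. Both relative slopes are then $O(\sigma_\bL)$, and the durations are $O(j^{-2})$. The last claim follows from \eqref{e.slopes}.
\end{proof}

We now estimate the diffusion created by each beam. Set $D_B=\theta_j\lambda_j^{-2}|\bar a^{f^B}|$. By \eqref{e.QV}, in the present units, $B$ contributes $O(\int(t'-t)^2D_B\,dt)$ to the quadratic variation of a height $\zeta(t')$. We will show that
\begin{equation}\label{e.env}
f^B\le2A_B\mathbf 1_{E_B^*}+e^{-j^3}\qquad\text{for }t\le T_B^*\text{ and }B=\bF,\bS,\bL.
\end{equation}

\begin{Lemma}\label{l.D}
At times at which \eqref{e.env} holds, and for $|v|\le4$,
\[
D_\bF\lessapprox\frac{N^{-1}}{(|t-T_\bF|+\delta)^2},\qquad
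D_\bS\lessapprox\frac{N^{-1}}{(|y|/\nu+N^{-17}\delta)(|t-T_\bS|+\delta)},\qquad
D_\bL\lessapprox\frac{N^2}{|t-T_\bS|+\delta}.
\]
Moreover, $\int\sup_{x,|v|\le4}D_\bM\,dt\lessapprox N^2$, where $x$ ranges over the positions of the other beams.
\end{Lemma}

\begin{proof}
Fix $(t,x)$. Let $\mu$ bound the area of the set of slopes $(\dot y_B,\dot\zeta_B)$ of the lines of $E_B^*$ through this point. In the variables $(v_2,v_3)$, this area is $\lambda_j\mu$. Integrating $|v-v_*|^{\gamma+2}\lesssim|v-v_*|^{-1}$ first in the remaining velocity variable, we lose only a factor $\log(1/(\lambda_j\mu))\lesssim j^2$. Thus $D_B\lesssim j^2\alpha_B\mu$.

For $\bF$, we may take
\[
\mu\approx\min\Big\{Y,\frac{\delta Y}{|t-T_\bF|}\Big\}\min\Big\{H,\frac{W_\bF}{|t-T_\bF|}\Big\}.
\]
For $B=\bS,\bL$, the slope $\omega=\dot\zeta_B$ lies in an interval of length $\lessapprox N^2/(|t-T_\bS|+\delta)$ or $\lessapprox N^2$, respectively. This follows from \eqref{e.slopes} and the condition on $\ho$. Fix $\omega$, and let $u=\dot y_B$. By \eqref{e.id},
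\begin{equation}\label{e.param}
s=t-\frac{y_{B^-}}{U_B+u},\qquad\hi=\zeta_B(t,x)+\omega(s-t)-\kappa_BU_B(s-T_{B^-}).
\end{equation}
Since $|\omega|=o(\kappa_BU_B)$ and $|u|=o(U_B)$, we have $|\partial_u\hi|\approx\kappa_B|y_{B^-}|/U_B$. Hence $u$ lies in an interval of length
\[
\lesssim\min\Big\{e_B,\frac{\sigma_{B^-}U_B}{\kappa_B|y_{B^-}|}\Big\}.
\]
This is $\lesssim\kappa_\bS^{-1}(|y|/\nu+N^{-17}\delta)^{-1}$ for $\bS$, and $\lessapprox N^2\kappa_\bL^{-1}(|t-T_\bS|+\delta)^{-1}$ for $\bL$. The three bounds now follow from \eqref{e.amp}. The mixer has velocity volume $O((r/j)^3)$ and is present for a time $O(r/j)$, which gives the last claim.
\end{proof}

The \emph{kick} on a path of $B^+$ is the contribution of $B$ to the quadratic variation of its outgoing height. Let $I_B=[T_B-\delta,T_B+\delta]$ for $B=\bF,\bS$, and let $I_\bL=[3/2,3]$.

\begin{Lemma}\label{l.kick}
If \eqref{e.env} holds for $B$, then the kick is $\lesssim\alpha_B\mathcal Q_B$. Conversely, suppose that $f^B\ge\pi_0A_B$ on $G_B$ for $t\in I_B$. Then the kick is $\gtrsim\pi_0\alpha_B\mathcal Q_B$ on every path of $B^+$ that goes through the whole encounter while remaining in $\hat E_{B^+}$.
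\end{Lemma}

\begin{proof}
The four factors of $\mathcal Q_B$ in \eqref{e.Q} are, in order: the weight $(T_{B^+}-t)^2$ in \eqref{e.QV}; the integral of the kernel in $\dot p$; the area of the slopes $(\dot y_B,\dot\zeta_B)$; and the duration of the encounter. The first is clear, and the last is bounded in Lemma~\ref{l.meet}.

For the second, note that the relative velocity $u$ of the two beams is horizontal up to $O(\eps)$. Hence $\nabla\zeta\cdot a(u)\nabla\zeta\approx|u|^{\gamma+2}$ in the original units. When $B=\bF$, we have $|u_2|\approx\nu$, and the path has $|\dot p|=o(\eta_\bF)$. Otherwise $|u|\approx1$.

For the third, the area is $O(YH)$ when $B=\bF$. For $B=\bS,\bL$, we parametrize the lines through $(t,x)$ by $(s,\hi)$. By \eqref{e.param}, the Jacobian of $(s,\hi)\mapsto(u,\omega)$ is $|y_{B^-}|/|t-s|^3\approx U_B/(T_B-T_{B^-})^2$. The windows for $s$ and $\hi$ have lengths comparable to $d_B$ and $\sigma_{B^-}$. This proves the upper bound.

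For the lower bound, keep only the part of the encounter in which $|y|\le\delta Y/2$, $|y_\bS|\le e_\bS\tau/2$, or $|p|\le\eta_\bL/4$, for $B=\bF,\bS,\bL$, respectively. Its duration is comparable to the fourth factor. Keep only the lines through the current point that have $|\dot p|\le\eta_B/4$ and satisfy the following:
\begin{itemize}
\item for $\bF$, the bounds $|y(1/2)|\le Y$ and $|\zeta_\bF(1/2)|\le H/2$;
\item for $\bS$, and for the relevant layer of $\bL$, the conditions on $s$ and $\hi$ with $q=1$.
\end{itemize}
These lines satisfy the remaining horizontal conditions with $q=1$. Indeed, for $\bF$ we have $|t-T_\bF|=o(\delta)$. For $\bS$ and $\bL$ we have $\dot y_B=(y_B+U_B(s-T_{B^-}))/(t-s)$, where $\nu\delta=o(e_\bS\tau)$ and $Y+\delta=o(e_\bL)$. The bound on $p(1)$ holds by our choice of the $\eta_B$. By Lemma~\ref{l.shadow}, these lines belong to $G_B$. The same computation as above then gives the lower bound.
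\end{proof}

We fix $c_0$ so that the upper bound reads: the kick on $B^+$ is at most $\frac12R_{B^+}\sigma_{B^+}^2$.

\subsection{Passing the blur along the chain: proof of Proposition \ref{p.domino}}

\begin{proof}[Proof of Proposition \ref{p.domino}]
Steps 1 and 2 apply to both $f^{J,0}$ and $f^{J,1}$.

\step{Step 1: quadratic variations.} Suppose that \eqref{e.env} holds for all beams up to the starting time of a path of $B$, and that this time is at most $T_B^*$. In the definition of $\hi$ for $\bS$ and $\bL$, freeze $s$ at its starting value, so that $\hi$ is a martingale. This changes $\hi$ by $O(N^C\eps)$ as long as the two heights are $O(N^C)$, which will be the case below.

Lemmas~\ref{l.meet}, \ref{l.D}, and \ref{l.kick} give the following bounds, in the sense of $\lessapprox$, for the contribution of each beam to each quadratic variation. The last column is a reference value.
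\[
\begin{array}{l|cccccc|c}
&\bL_{j+1}&\bF&\bS&\bL&\bM&\bF_{j-1}&\text{reference}\\\hline
\bF,\ \ho&\text{kick}&N^{-1}&N^{-48}&N^{-10}&N^{-2}&0&\sigma_\bF^2=1\\
\bF,\ \hi&1&N^{34}&N^{22}&N^2&N^2&0&H^2\approx N^{70}\\
\bS,\ \ho&0&\text{kick}&N^{-1}&N^{-68}&N^{-2}&0&\sigma_\bS^2=N^4\\
\bS,\ \hi&0&N^{-90}&N^{-1}&N^{-10}&N^{-2}&0&\sigma_\bF^2=1\\
\bL,\ \ho&0&N^{-24}&\text{kick}&N^2&N^2&N&\sigma_\bL^2=N^4\\
\bL,\ \hi&0&N^{-24}&N^{-68}&N^2&N^{-2}&N&\sigma_\bS^2=N^4
\end{array}
\]
The entries are obtained by inserting the weight $(t'-t)^2$ in the following estimates.
\begin{itemize}
\item The entries for a beam acting on itself are integrals of the bounds in Lemma~\ref{l.D}. On a path of $\bS$, we use $|y|/\nu\approx|t-s|$, up to $O(N^C\eps)$.
\item On a path of $\bF$, we have $\int D_\bS\,dt\lessapprox N^{22}$, accumulated within $O(\delta)$ of $T_\bF$.
\item On a path of $\bF$ or $\bS$, we have $\int D_\bL\,dt\lessapprox N^2$. For $\bS$ this is accumulated within $O(\delta)$ of $T_\bS$, and for $\bF$ within $O(\tau)$ of $T_\bF$.
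\item On a path of $\bL$, we have $\int D_\bF\,dt\lessapprox N^{-1}\tau^{-2}\delta$. Also $D_{\bF_{j-1}}\lessapprox N$ in the present units.
\item The mixer acts within $O(r)$ of $T_\bF$, $T_\bS$, and $s$.
\item The contribution of $B^-$ to $\hi$ is the kick with a different weight. It is multiplied by $(\delta Y/(\nu\tau))^2$ for $\bS$, by $(\delta/N)^2$ for $\bL$, and by at most a constant for $\bF$.
\end{itemize}
We need one more bound. On a path of $\bF$, at times $t\le T_\bF-r/2$,
\begin{equation}\label{e.early}
\text{the beams other than $\bM$ contribute $\lessapprox N^{-1}/r=N$ to the quadratic variation of $\hi$.}
\end{equation}
Its reference value is $(\sigma^-)^2\approx N^2$.

Every entry other than a kick is $\lessapprox N^{-1}$ times its reference value. We now fix $n$ so large that the sum of these entries, in each row and in \eqref{e.early}, is at most $j^{-5}$ times the reference value.

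By \eqref{e.tail}, the following hold on paths of $B$, outside an event of probability $O(e^{-cj^4})$.
\begin{enumerate}
\item[(a)] The height $\ho$ varies by at most $W_B/2$. On the part of the path with no kick, it varies by at most $\sigma_B/2$. The same bound holds on the whole path if the kick is negligible.
\item[(b)] For $B=\bS,\bL$, the height $\hi$ varies by at most $\sigma_{B^-}/2$.
\item[(c)] For $B=\bF$, the height $\hi$ varies by at most $H/4$. On $[0,T_\bF-2r]$, it varies by at most $\sigma^-/2$.
\end{enumerate}

\step{Step 2: proof of \eqref{e.env}.} By (a), (b), and (c), a path that starts outside $E_B^*$ ends in the support of $\psi_B$ with probability $O(e^{-cj^4})$. By \eqref{e.FK}, this gives \eqref{e.env} at the starting time.

To remove the circularity, we argue by induction over time steps of a tiny length depending on $J$. During the most recent step we use only $|\bar a^f|\lesssim1$. This adds a negligible amount to every quadratic variation in the finitely many generations present. Thus \eqref{e.env} holds at all the stated times, and so do the conclusions of Step~1.

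\step{Step 3: the edges of $f^{J,0}$ stay sharp.} We claim that, for $t\le T_B^*$, the function $f^B$ is $O(e^{-cj^4})$ on the lines of $E_B^*$ with $\ho>4\sigma_B$. For $\bF_J$ there is no kick, and the claim follows from (a).

Suppose that the claim holds for $B^-$, and consider a path that ends in $E_B(3)$. Outside the exceptional events above, it is a path of $B$ that lies in $\hat E_B$ during the encounter with $B^-$. By Lemma~\ref{l.shadow}, every line of $E^*_{B^-}$ through its position at such a time has $\ho\ge5\sigma_{B^-}$. Hence $f^{B^-}$ is negligible at that position for all velocities, and the kick is negligible. By (a), the path started with $\ho\le4\sigma_B$. The claim for $B$ follows from \eqref{e.FK}.

At $t=2$, the only other beam that meets $\bL$ is $\bF_{j-1}$, whose velocities are at distance $\approx1$ from those of $\bL$. This proves the first inequality in the proposition.

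\step{Step 4: the mixer.} Consider a path that starts in $G_\bF$ at a time in $I_\bF$. We claim that, with probability $\gtrsim j^{-6}$, at time $T_\bF-2r$ it satisfies $|\hi-10\sigma^-|\le\sigma^-$ in some layer.

By \eqref{e.FK} and \eqref{e.straight}, $f^\bM$ differs from the free transport of $\fin^\bM$ by $O(N^C\eps A_\bM)$ on $E_\bM(4)$, and it is negligible elsewhere. On a straight path, its contribution to the quadratic variation of $\hi$ is therefore $q_0+O(N^C\eps)$. Here $q_0$ is deterministic: it is computed from free transport along the starting line. That line crosses the center of the mixer, with relative velocity close to $e_1+e_3$. Thus $q_0\approx\theta_j\lambda_j^{-2}A_\bM(r/j)^4=(P^-)^2$.

In view of \eqref{e.early}, the total quadratic variation of $\hi$ on $[T_\bF-2r,T_\bF-r/2]$ lies within $j^{-4}(\sigma^-)^2$ of $q_0$, except with negligible probability. By (c), we have $|\zeta_\bF(1/2)|\le3H/4$ at time $T_\bF-r/2$, so the center of one of the windows is within $P^-$ of this value. Apply \eqref{e.DDS}, conditionally on the path down to that time. The probability of landing in that window is $\gtrsim\sigma^-/P^-\approx j^{-6}$, as claimed.

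\step{Step 5: the edges of $f^{J,1}$ are blurred.} We show, by induction along the chain, that
\begin{equation}\label{e.leak}
f^B\gtrsim\pi_BA_B\quad\text{on }G_B\text{ for }t\in I_B,\qquad\text{where }\pi_\bF=j^{-9},\quad\pi_\bS=j^{-5},\quad\pi_\bL=j^{-3}.
\end{equation}
For $\bF_J$, this follows from Step~4, (a), and (c), because its datum was widened.

Assume \eqref{e.leak} for $B^-$. Consider first $B=\bS$ or $\bL$, and a path starting in $G_B$ at a time in $I_B$. By (a) and (b), it remains in $\hat E_B$ except with negligible probability. In all cases $\pi_{B^-}R_B\gtrsim j$. By Lemma~\ref{l.kick}, the kick is therefore $\gtrsim j\sigma_B^2$. For large $j$, the total quadratic variation of $\ho$ thus lies in $[\sigma_B^2,R_B\sigma_B^2]$. The reflection principle gives
\[
\PP(\beta_q\le-21\text{ for all }q\in[1,R_B])\ge\PP(\beta_1\le-22)\,\PP\Big(\max_{q\le R_B}\beta_q\le1\Big)\gtrsim R_B^{-1/2}.
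\]
By \eqref{e.DDS}, the path ends with $\ho\le0$ with probability $\gtrsim R_B^{-1/2}$. By (a) and (b), it then ends in $E_B(2)$, where $\fin^B=A_B$, up to an event of negligible probability. Now \eqref{e.FK} gives \eqref{e.leak}. The constant obtained does not depend on the one in the induction hypothesis, so the constants do not deteriorate along the chain.

For $B=\bF$, we first apply Step~4. On the event found there, $\ho\le21$ at time $T_\bF-2r$, by (a). The preceding argument applies to the rest of the path, with (c) in place of (b). The resulting probability is $\gtrsim j^{-6}R_\bF^{-1/2}=j^{-9}$.

This completes the induction. The case $B=\bL$, $t=2$ of \eqref{e.leak} is the second inequality in the proposition.
\end{proof}

\end{document}
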